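\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\def\bR{\mathbf{R}}
\def\bH{\mathbf{H}}
\def\fH{\mathfrak{H}}
\def\fK{\mathfrak{K}}
\def\fs{\mathfrak{s}}
\def\fw{\mathfrak{w}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\sV{\mathsf{V}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\g{\gamma}
\def\lam{\lambda}
\def\om{\omega}
\def\Om{\Omega}
\def\z{\zeta}
\def\d{\partial}
\def\grad{\nabla}
\def\la{\langle}
\def\ra{\rangle}
\def\ls{\lesssim}
\def\dd{\,\mathrm{d}}
\def\dG{\mathrm{d}\Gamma}
\def\OP{\mathrm{OP}}
\def\one{\mathbf{1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ba}{\begin{aligned}}
\newcommand{\ea}{\end{aligned}}
\newcommand{\lb}{\label}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}

\newtheorem{Thm}{Theorem}[section]
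\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Mean-Field Limit of the Quantum Coulomb Gas]{The Mean-Field Limit of the Quantum Coulomb Gas:\\ Application to the Vlasov--Poisson Equation\\ at Fixed Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $N$-body Schr\"odinger dynamics with the exact Coulomb or Newton interaction in $\bR^3$ is approximated by the Hartree dynamics, uniformly in $\hbar\in[N^{-3/4+\eps},1]$. The approximation holds in trace norm, on every bounded time interval, for factorized mixed states with a smooth symbol, and it leads to the Vlasov--Poisson equation as $\hbar\to0$. The range of $\hbar$ goes below the threshold $N^{-1/2}$ and contains $\hbar=N^{-2/3}$. Our main application is therefore a derivation of the Vlasov--Poisson equation from the Coulomb Hamiltonian with no small parameter, in the limit of high temperature at fixed density. The proof combines a weighted count of the excitations of the square root of the density operator with an interaction Morawetz estimate for the particles that have undergone a close collision.
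\end{abstract}


\maketitle

\section{Introduction and Main Result}

\subsection{The Mean-Field Limit for $N$ Particles with Coulomb Interaction}

A large system of identical point charges, or point masses, in $\bR^3$ is expected to obey the Vlasov--Poisson equation
\be\lb{VP}
\d_tf+v\cdot\grad_xf-\grad_x(V\star\rho_f)\cdot\grad_vf=0\,,\qquad\rho_f:=\int f\dd v\,,\qquad V(x):=\pm\frac1{|x|}\,.
\ee
In classical mechanics, the corresponding statement is known for Lipschitz forces \cite{BH,Dob}, for mildly singular or locally square integrable forces \cite{HJ,BDJ}, and for the Coulomb force in dimension $2$ \cite{DJ}. In dimension $3$, it is known for all sub-Coulomb forces with a vanishing noise \cite{NN}, and for the Coulomb force with a vanishing cutoff \cite{LaP} or for monokinetic data \cite{Ser}. The derivation of \eqref{VP} from Newton's equations remains open.

In quantum mechanics with $\hbar$ fixed, the Coulomb singularity is not an obstacle, and the mean-field limit leads to the Hartree equation \cite{EY,RS,Pickl}. The Hartree equation leads in turn to \eqref{VP} as $\hbar\to0$: see \cite{LiP,LS}. However, the error bounds in the first limit grow exponentially in a power of $1/\hbar$ (see \cite{BPG}), so that combining the two limits requires $N$ to be exponentially large.

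Golse and Paul \cite{GP} proved a convergence rate that is uniform in $\hbar\in(0,1]$ for smooth potentials; see also \cite{GMP,GPP,GLW} for Lipschitz forces. For the Coulomb potential, the same authors treated the joint limit for monokinetic data \cite{GP2}. For states with a velocity spread, the closest result is due to Chong, Lafleche and Saffirio \cite{CLS}. It concerns fermions with $N^{-1/2}\ll\hbar\ls N^{-1/3}$, and holds on times of order one for the potentials $\pm|x|^{-a}$ with $a<1/2$. In the Coulomb case it requires a cutoff, or times of order $\sqrt\hbar$. These authors observe that the condition $N\hbar^2\to\infty$ might be only technical.

The main result of this article is Theorem \ref{T-Main}. It treats the exact Coulomb potential, of either sign, on arbitrary time intervals, in a range where $N\hbar^2$ may tend to $0$. This range includes the Coulomb gas at fixed density (Corollary \ref{C-Gas}).

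\smallskip
We first fix some notation. Let $\fH:=L^2(\bR^3)$, let $\|\cdot\|_{\mathrm{tr}}$ be the trace norm, and let $\OP_\hbar[h]$ be the Weyl operator with integral kernel
$$
(2\pi\hbar)^{-3}\int_{\bR^3}h\left(\tfrac{X+Y}2,v\right)e^{iv\cdot(X-Y)/\hbar}\dd v\,.
$$
If $h$ is real-valued and $\|h\|_{L^2}=1$, then
$$
R_\hbar[h]:=(2\pi\hbar)^3\OP_\hbar[h]^2
$$
is a density operator on $\fH$. For $h$ in the Schwartz class, its Wigner transform is $h^2+O(\hbar^2)$. We denote by $F_{N:j}$ the $j$-particle marginal of a density operator $F_N$ on $\fH^{\otimes N}$.

Let $h^{in}\in C^\infty_c(\bR^6)$ be real-valued, with $\|h^{in}\|_{L^2}=1$. Equation \eqref{VP} with initial data $(h^{in})^2$ has a global smooth solution $f$, compactly supported on bounded time intervals \cite{Pfa,Rein}. Transporting $h^{in}$ along the characteristics, we write $f(t)=h(t)^2$.

\begin{Thm}\lb{T-Main}
Let $R(t)$ be the solution of the Hartree equation
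\be\lb{Hartree}
i\hbar\d_tR=[-\tfrac12\hbar^2\Delta+V\star\rho_R,R]\,,\qquad R(0)=R_\hbar[h^{in}]\,,
\ee
where $\rho_R(X):=R(X,X)$. Let $F_N(t)$ be the solution of
\be\lb{vN}
i\hbar\d_tF_N=[\mathscr H_N,F_N]\,,\qquad F_N(0)=R(0)^{\otimes N}\,,
\ee
where
$$
\mathscr H_N:=\sum_{j=1}^N-\tfrac12\hbar^2\Delta_{X_j}+\frac1N\sum_{1\le j<l\le N}V(X_j-X_l)\,.
$$
For each $T>0$ and $\eps\in(0,\frac18]$, there exists $C\equiv C(h^{in},T,\eps)$ such that, for all $1\le j\le N$, all $t\in[0,T]$ and all $\hbar\in[N^{-3/4+\eps},1]$,
\be\lb{Rate}
\|F_{N:j}(t)-R(t)^{\otimes j}\|_{\mathrm{tr}}\le C\sqrt j\,N^{-\eps/5}\,,\qquad\|R(t)-R_\hbar[h(t)]\|_{\mathrm{tr}}\le C\hbar^2\,.
\ee
\end{Thm}

By the Calder\'on--Vaillancourt theorem, the Wigner transform of $F_{N:1}(t)$ is therefore equal to $f(t)+O(N^{-\eps/5}+\hbar^2)$ when tested against a function with bounded derivatives of all orders. The new part of the theorem is the first inequality in \eqref{Rate}; estimates like the second one are known \cite{LS}.

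The theorem does not cover $\hbar\le N^{-3/4}$, and in particular it does not settle the classical problem. As in \cite{GP}, the initial state is factorized, which means Maxwell--Boltzmann statistics; we do not treat the Fermi--Dirac or Bose--Einstein statistics. We have not tried to optimize the rate $N^{-\eps/5}$.

\subsection{The Coulomb Gas at Fixed Density}

Since $V$ is homogeneous, the mean-field scaling amounts to a choice of units. In atomic units the Hamiltonian is
\be\lb{Hphys}
\sum_{j=1}^N-\tfrac12\Delta_{y_j}+\sum_{1\le j<l\le N}V(y_j-y_l)\,.
\ee
Consider a gas with density $n$ and kinetic energy $\theta$ per particle. Measure lengths in units of the Debye length $(\theta/n)^{1/2}$, and times in units of the plasma period $n^{-1/2}$. Then \eqref{Hphys} becomes $\theta\mathscr H_N$ and the dynamics becomes \eqref{vN}, with
$$
N=\theta^{3/2}n^{-1/2}\,,\qquad\hbar=n^{1/2}\theta^{-1}\,,\qquad\hbox{so that }n=N^4\hbar^6\,.
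$$
Thus the condition $\hbar\ge N^{-1/2}$ requires at least $N$ particles per cubic Bohr radius. Theorem \ref{T-Main} allows $n$ to stay bounded, and even to tend to $0$ like $N^{-1/2+6\eps}$. Choosing $n=1$, so that $\hbar=N^{-2/3}$ and $\eps=\frac1{12}$, gives the following statement.

\begin{Cor}\lb{C-Gas}
Set $h_N(t,y,p):=N^{-1}h(t,N^{-1/3}y,N^{-1/3}p)$, and let $F_N(t)$ evolve under the Hamiltonian \eqref{Hphys}, with Planck constant $1$, from $R_1[h_N(0)]^{\otimes N}$. Then, for all $T>0$ and $1\le j\le N$,
$$
\sup_{0\le t\le T}\|F_{N:j}(t)-R_1[h_N(t)]^{\otimes j}\|_{\mathrm{tr}}\le C(h^{in},T)\sqrt j\,N^{-1/60}\,.
$$
\end{Cor}

\subsection{Outline of the paper}

In section \ref{S-Root}, we write $F_N=\Psi^2$ and regard the Hilbert--Schmidt operator $\Psi$ as a bosonic wave function in twice as many variables. This purification has been used for fermions in \cite{BJPSS,CLS}. Liang and Wang \cite{LW} combined it with the counting method of Pickl \cite{Pickl} at fixed $\hbar$.

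The following heuristic explains why one cannot simply count the excitations of $\Psi$. A close collision creates two excitations with high frequency in phase space, which we call \emph{hard}. Each of them shifts the phase of every other particle by about $1/(N\hbar)$, and so creates about $1/(N\hbar^2)$ further excitations. This number is large when $\hbar\ll N^{-1/2}$. However, almost all the new excitations have low frequency, and these are nearly harmless.

In section \ref{S-Count}, we accordingly give each excitation a weight which grows with its frequency and saturates at the frequency $N^{1/4}$. Two monotone quantities then take into account the short duration of collisions. Below the saturation frequency, we use a ghost weight in the sense of Alinhac \cite{Ali}. Above it, we use an interaction Morawetz multiplier \cite{Mor,CKSTT}, restricted to the hard excitations, in the role of Glimm's interaction potential \cite{Glimm}. Two-body Morawetz multipliers have recently been applied to classical cumulants by Nam and Nguyen \cite{NN}.

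Theorem \ref{T-Main} is proved in section \ref{S-Proof}, by means of a commutator inequality stated as Lemma \ref{L-Key}. The Coulomb potential is logarithmically critical for this inequality, and it is essential to obtain a growth rate $o(\log N)$. Section \ref{S-Two} gathers the necessary two-body estimates, and Lemma \ref{L-Key} is proved in section \ref{S-Key}. The regularity of the Hartree solution is discussed in Appendix \ref{A-Hartree}.

\section{The Square Root of the Density Operator}\lb{S-Root}

\subsection{Doubling the variables}

To a Hilbert--Schmidt operator on $\fH$ with kernel $K(X,Y)$, we associate the function
$$
\psi(x,\eta):=\hbar^{3/2}K(X,Y)\,,\qquad X=x+\tfrac12\hbar\eta\,,\quad Y=x-\tfrac12\hbar\eta\,.
$$
This defines a unitary map onto $\fK:=L^2(\bR^3_x\times\bR^3_\eta)$. It sends $(2\pi\hbar)^{3/2}\OP_\hbar[h]$ to $(2\pi)^{-3/2}\int h(x,v)e^{iv\cdot\eta}\dd v$. We denote by $\hat\psi$ the unitary Fourier transform in $x$ only, so that $\hat\psi$ is a function of the \emph{frequency} $\z=(k,\eta)$. Functions of $\z$ are identified with Fourier multipliers, and
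$$
\|\psi\|_s:=\|\la\z\ra^s\hat\psi\|_{L^2}\,,\qquad\la\z\ra:=(1+|\z|^2)^{1/2}\,.
$$
Lower indices indicate the particles on which an operator acts.

Set $K^{in}:=(2\pi\hbar)^{3/2}\OP_\hbar[h^{in}]$ and
$$
\Psi(t):=e^{-it\mathscr H_N/\hbar}(K^{in})^{\otimes N}e^{it\mathscr H_N/\hbar}\,.
$$
Then $F_N=\Psi\Psi^*$. As an element of $\fK^{\otimes N}$, $\Psi$ is a symmetric unit vector, and it solves
$$
i\d_t\Psi=\bH\Psi\,,\qquad\bH:=\sum_j\cT_j+\frac1N\sum_{j<l}W_{jl}\,,
$$
where
$$
\cT:=-\grad_x\cdot\grad_\eta=-ik\cdot\grad_\eta\,,\qquad W=W_{12}:=\frac{V(X_1-X_2)-V(Y_1-Y_2)}\hbar\,.
$$
In Fourier variables,
\be\lb{WFourier}
\widehat{W\psi}(\z_1,\z_2)=\int_{\bR^3}\hat W(q,\eta_1-\eta_2)\,\hat\psi(\z_1',\z_2')\dd q\,,
\ee
where, here and below, $\z_1':=(k_1-q,\eta_1)$ and $\z_2':=(k_2+q,\eta_2)$, and where
\be\lb{What}
\hat W(q,\eta):=\pm\frac{i\sin(\hbar q\cdot\eta/2)}{\pi^2\hbar|q|^2}\,,\qquad|\hat W(q,\eta)|\le\min\left(\frac{|\eta|}{|q|},\frac1{\hbar|q|^2}\right)\,.
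\ee

Likewise $R(t)=K(t)^2$, where the self-adjoint operator $K(t)$ corresponds to the solution $\phi(t)$ of
\be\lb{Hphi}
i\d_t\phi=(\cT+U[\phi])\phi\,,\qquad U[\phi](x_1,\eta_1):=\int W\,|\phi(x_2,\eta_2)|^2\dd x_2\dd\eta_2\,.
\ee
Self-adjointness means that $\phi(x,-\eta)=\overline{\phi(x,\eta)}$. For such a function, $X$ and $Y$ have the same law $\rho$ under $|\phi|^2$, so that
\be\lb{Uform}
U[\phi]=\frac{V\star\rho(X)-V\star\rho(Y)}\hbar=\int\hat W(q,\eta)\hat\rho(q)e^{iq\cdot x}\dd q\,,
\ee
with $\hat\rho(q):=\int e^{-iq\cdot X}\rho(X)\dd X$. The next proposition is proved in Appendix \ref{A-Hartree}.

\begin{Prop}\lb{P-Reg}
For all $s\ge0$ and $T>0$, there exists $C$ such that, for all $\hbar\in(0,1]$ and $t\in[0,T]$,
$$
\|\phi(t)\|_s+\|\grad_\eta\phi(t)\|_s\le C\,,\qquad\|K(t)-(2\pi\hbar)^{3/2}\OP_\hbar[h(t)]\|_{\mathrm{HS}}\le C\hbar^2\,.
$$
\end{Prop}

\subsection{Parameters and reference state}

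From now on, $A\ls B$ means $A\le CB$ with $C$ independent of $N$, $\hbar$ and $t\in[0,T]$, and $A\approx B$ means $A\ls B\ls A$. We may assume that $N$ is large. Set
$$
\lam:=N^{1/4}\,,\quad L:=N^{\eps/4}\,,\quad\tau:=N^{-\eps/2}\,,\quad M:=N^{9\eps/20}\,,
$$
$$
\ell:=\log(e/\hbar)\,,\quad d:=\ell^{-11/20}\,,\quad\mu:=\ell^{17/40}\,.
$$
Then $\hbar\le d\le1$ and $\ell\ls\log N$, and the assumption $\hbar\ge N^{-3/4+\eps}$ implies that
\be\lb{Small}
\frac\lam{N\hbar}+\frac{L\log N}{\lam\hbar\sqrt N}+\frac{\lam^{5/2}}{N\sqrt\hbar}+\frac1{N\hbar^{4/3}}+\frac{\lam^{3/2}}{\sqrt N}+\frac L{\sqrt\lam}\ls\tau\,.
\ee
The first two terms explain the exponent $3/4$: they require $(\hbar\sqrt N)^{-1}\ll\lam\ll N\hbar$.

Fix a smooth function $\sigma:[0,\infty)\to[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The reference state $\vp(t)$ is $(1-\sigma(2|\z|/L))\phi(t)$, normalized in $\fK$. Thus $\hat\vp$ is supported in $\{|\z|\le L\}$, and $\vp$ has the same symmetry and satisfies the same bounds as $\phi$. Set $U:=U[\vp]$. Proposition \ref{P-Reg} with $s$ large, together with \eqref{A2}, shows that
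\be\lb{Resid}
\|\vp-\phi\|+\|i\d_t\vp-(\cT+(1-\tfrac1N)U)\vp\|\ls\frac1N\,.
\ee
The density of $\vp$ satisfies $|\hat\rho(q)|\ls\la q\ra^{-4}\one_{|q|\le2L}$. In particular $\widehat{U\vp}$ is supported in $\{|\z|\le4L\}$.

\subsection{Excitations}

Let $P:=|\vp\ra\la\vp|$ and $Q:=I-P$. As in \cite{LNSS}, we identify a symmetric vector $\sum_n\vp^{\otimes(N-n)}\otimes_s\Om_n$ of $\fK^{\otimes N}$, where $\Om_n\in(Q\fK)^{\otimes_sn}$, with the element $\Om=(\Om_n)_{n\le N}$ of the bosonic Fock space over $Q\fK$. This space is viewed as a subspace of the Fock space over $\fK$. Then $\sum_jQ_j$ becomes the number operator $\cN$, and each creation or annihilation operator of the mode $\vp$ contributes a factor $\sqrt{N-\cN}$. We write
$$
\Om^{(j)}(\z_1,\ldots,\z_j):=a(\z_1)\cdots a(\z_j)\Om\,,
$$
where $a(\z)$ is the annihilation operator. This is an element of $\fK^{\otimes j}$ with values in the Fock space of the remaining excitations, which we call the \emph{spectators}.

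\section{A Weighted Count of the Excitations}\lb{S-Count}

\subsection{The one-body weight}

Set
$$
\g(\z):=\min\left(1,\frac{L+|\z|}\lam\right)\,,\qquad\g(q):=\g(q,0)\,,\qquad\Pi(\z):=\sigma(|\z|/\lam)\,.
$$
The multiplier $\Pi$ selects the hard excitations. Choose two smooth functions $g_0$ and $\vartheta$ of $|\z|$ with the following properties.
\begin{itemize}
\item $g_0=g_*:=L^2/\lam^2$ for $|\z|\le4L$, $g_0=1$ for $|\z|\ge\lam$, $g_0\approx\g^2$ and $|\grad g_0|\ls\g/\lam$.
\item $0\le\vartheta\le1$, $\vartheta=1$ for $5L\le|\z|\le7\lam$, $\vartheta=0$ for $|\z|\notin[4L,8\lam]$, and $|\grad\vartheta|\ls1/|\z|$.
\end{itemize}
Define
$$
g:=g_0\left(1-\frac{\vartheta\,k\cdot\eta}{2|\z|\la\eta\ra}\right)\,,\qquad D:=\g^2\left(1+\frac{\vartheta\,|k|^2}{|\z|\la\eta\ra^3}\right)\,.
$$
Notice that $g\approx\g^2$, and that $gP=g_*P$ and $\Pi P=0$.

\begin{Lem}\lb{L-Weight}
There exist $C,c_0>0$ such that $i[\cT,g]\le C\g^2-c_0D$. Moreover, if $u=g$ or $u=\Pi$, and if $\z=(k,\eta)$ and $\z'=(k-q,\eta)$, then
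\be\lb{Adm}
|u(\z)-u(\z')|\ls\min\left(1,\frac{|q|}\lam\right)\max(\g(\z),\g(\z'))\,\one_{\min(|\z|,|\z'|)\le8\lam}\,.
\ee
\end{Lem}

\begin{proof}
One has $i[\cT,g]=k\cdot\grad_\eta g$ and $k\cdot\grad_\eta(k\cdot\eta/\la\eta\ra)\ge|k|^2/\la\eta\ra^3$. The terms in which the derivative falls on $g_0$, $\vartheta$ or $1/|\z|$ are $O(\g^2)$. Next, $u$ is constant for $|\z|\ge8\lam$ and $|\grad_ku|\ls\g/\lam$, which gives \eqref{Adm} for $|q|\le\lam$. For $|q|\ge\lam$, one has $\max(\g(\z),\g(\z'))\ge\frac12$.
\end{proof}

\subsection{The two-body multiplier}

On $\fK^{\otimes2}$, set $\xi:=(X_1-X_2)/\hbar$, and let $p:=-i\grad_\xi$ at fixed $X_1+X_2$, $Y_1$ and $Y_2$. Then $\cT_1+\cT_2-p^2/\hbar$ acts only on the latter three variables. Set
$$
Z(\xi):=\sum_{j\ge0}\frac1{(1+j)^{6/5}}\frac\xi{(4^j+|\xi|^2)^{1/2}}\,,\qquad\chi:=1-\sigma(\hbar|\xi|/d)\,,
$$
and
$$
A^X:=\chi\la p\ra^{-1}\big(C_0\la p\ra-Z\cdot p-p\cdot Z\big)\la p\ra^{-1}\chi\,.
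$$
The vector field $Z$ and all its derivatives are bounded, so that multiplication by $Z$ is bounded on $H^{1/2}$. We can therefore fix $C_0$ such that $\pm(Z\cdot p+p\cdot Z)\le C_0\la p\ra$. Define $A^Y$ in the same way, exchanging $X$ and $Y$ and replacing $Z$ by $-Z$. Then $A:=A^X+A^Y$ is bounded and nonnegative.

\begin{Def}\lb{D-L}
Let $\Theta(y):=y^2+y^3/M$ and $B:=\Pi_1\Pi_2A\Pi_1\Pi_2$. Set
$$
\cG:=1+\sum_{j}(g-g_*P)_j\,,\qquad\cB:=\sum_{j\ne l}B_{jl}\,,\qquad\cL:=\Theta(\cG)+\mu\cB\,.
$$
\end{Def}

The operator $\cL$ is bounded, and depends on time only through $P$. Both $\cG$ and $\cB$ commute with $\cN$. In Fock space, $\cG=1+\dG(g)$ and $\la\Om,\cB\Om\ra=\la\Om^{(2)},B\Om^{(2)}\ra\ge0$. In particular
\be\lb{GN}
\cL\ge\Theta(\cG)\ge\cG^2\,,\qquad g_*\cN\ls\cG\,.
\ee

\section{Uniformity in $\hbar$: Proof of Theorem \ref{T-Main}}\lb{S-Proof}

The proof rests on the following inequality, which is established in section \ref{S-Key}.

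\begin{Lem}\lb{L-Key}
The quadratic form $\dot\cL:=\d_t\cL+i[\bH,\cL]$, defined on the symmetric elements of $H^2(\bR^{6N})$, is bounded (by a constant depending on $N$), and satisfies
$$
\dot\cL\ls\ell^{39/40}\cL+\frac{\cL^2}M+\ell^3\,.
$$
\end{Lem}

\step1 Set
$$
\alpha(t):=\la\Psi,\cL(1+\cL/M)^{-1}\Psi\ra=M-M\la\Psi,(1+\cL/M)^{-1}\Psi\ra\,.
$$
The group $e^{-it\bH}$ preserves $H^2(\bR^{6N})$. By Lemma \ref{L-Key}, the operator $e^{it\bH}\cL(t)e^{-it\bH}$ is therefore Lipschitz continuous in $t$, with weak derivative $e^{it\bH}\dot\cL e^{-it\bH}$. The resolvent identity gives
$$
\dot\alpha=\la\tilde\Psi,\dot\cL\tilde\Psi\ra\,,\qquad\tilde\Psi:=(1+\cL/M)^{-1}\Psi\,.
$$
Since $\la\tilde\Psi,(\cL+\cL^2/M)\tilde\Psi\ra=\alpha$, we obtain
$$
\dot\alpha\ls\ell^{39/40}\alpha+\ell^3\,.
$$

\step2 One has $\cL\vp^{\otimes N}=\Theta(1)\vp^{\otimes N}$, and $\|\Psi(0)-\vp(0)^{\otimes N}\|\ls N^{-1/2}$ by \eqref{Resid}. Hence $\alpha(0)\ls1$. By Gronwall's lemma,
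$$
\sup_{0\le t\le T}\alpha(t)\ls\ell^3\exp(C\ell^{39/40})\ls N^{\eps/20}\,.
$$

\step3 The function $y\mapsto y/(1+y/M)$ is operator monotone. Hence \eqref{GN} implies that $\la\Psi,\one_{\cG^2\ge M}\Psi\ra\le2\alpha/M$. Since $\cN\le N$ and $\cN\ls\lam^2\cG$,
$$
\frac{\la\Psi,\cN\Psi\ra}N\ls\frac{\lam^2\sqrt M}N+\frac\alpha M\ls N^{-2\eps/5}\,.
$$

\step4 Let $\Gamma_j$ be the $j$-particle marginal of $|\Psi\ra\la\Psi|$, acting on $\fK^{\otimes j}$. Since $I-P^{\otimes j}\le Q_1+\ldots+Q_j$,
$$
\|\Gamma_j-P^{\otimes j}\|_{\mathrm{tr}}\le2\big(1-\la\vp^{\otimes j},\Gamma_j\vp^{\otimes j}\ra\big)^{1/2}\ls\sqrt j\,N^{-\eps/5}\,.
$$
By \eqref{Resid}, replacing $\vp$ with $\phi$ costs $O(j/N)$. The partial trace over $Y_1,\ldots,Y_j$ does not increase the trace norm, and maps $\Gamma_j$ to $F_{N:j}$ and $|\phi\ra\la\phi|^{\otimes j}$ to $R^{\otimes j}$. This proves the first inequality in \eqref{Rate}. The second one follows from Proposition \ref{P-Reg}, because $\|K^2-K_0^2\|_{\mathrm{tr}}\le2\|K-K_0\|_{\mathrm{HS}}$ whenever $\|K\|_{\mathrm{HS}}=\|K_0\|_{\mathrm{HS}}=1$. \qed

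\section{Two-Body Estimates}\lb{S-Two}

All the estimates of this section extend to functions with values in an auxiliary Hilbert space. Set
$$
\Xi:=W(\vp\otimes\vp)\,,\qquad\sV\psi:=N^{-1/2}W(\psi\otimes\vp)\,.
$$
The vector $\Xi$ describes the creation of two excitations. The operator $\sV:\fK\to\fK^{\otimes2}$ describes the creation of excitation $2$ by excitation $1$.

When $\beta$ is one of the functions $\sigma$, $\sigma^2$, $\sigma(4\,\cdot)$ and $\sigma(\cdot/3)$, we denote by $W^\beta$, $\Xi^\beta$ and $\sV^\beta$ the objects obtained by inserting $\beta(|q|/\lam)$ in \eqref{WFourier}. For $\beta=\sigma(\cdot/3)$ we write $\Xi^>$ and $\sV^>$, and we set $\sV^<:=\sV-\sV^>$. Because of the support of $\hat\vp$,
\be\lb{Supp}
\Xi^>=\Pi_1\Pi_2\Xi^>\,,\qquad\sV^>=\Pi_2\sV^>\,.
\ee
Finally, set
$$
\om_X:=(\hbar^2+|X_1-X_2|^2)^{-1/2}\,,\qquad\om:=\om_X+\om_Y\,,\qquad w:=\om^{1/2}\la\eta_2\ra^{-2}\,,
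$$
where $\om_Y$ is defined like $\om_X$.

\subsection{The short-range part of the potential}

\begin{Lem}\lb{L-Short}
Let $\chi_{13}$ be the cutoff $\chi$ for the pair $(1,3)$, in either the $X$ or the $Y$ variables. For all $\psi\in\fK$,
$$
\|w^{-1}\Xi^\beta\|\ls\ell^{1/2}\,,\quad\|w^{-1}\chi_{13}(\Xi^\beta\otimes\psi)\|\ls d^{3/2}\ell^{1/2}\|\psi\|\,,\quad\|w^{-1}\sV^\beta\psi\|\ls\tau\|\g\psi\|\,.
$$
\end{Lem}

\begin{proof}
The potential $V^\beta$ corresponding to $W^\beta$ satisfies $|\grad^nV^\beta(z)|\ls|z|^{-1-n}\la\lam z\ra^{-4}$ for $n=0,1$. Write $r=x_1-x_2$ and $\eta=\eta_1-\eta_2$. For $|r|\ge2\hbar\la\eta\ra$, the mean value theorem gives $|W^\beta|\ls|\eta||r|^{-2}\la\lam r\ra^{-4}$, while $\om_X^{-1}\approx|r|$. For $|r|\le4\hbar\la\eta\ra$, we bound the two terms of $W^\beta$ separately and use $\om_X^{-1}\ls\hbar\la\eta\ra$. This gives
\be\lb{Int1}
\int_{|r|\ge2\hbar\la\eta\ra}\frac{|W^\beta|^2}{\om_X}\dd r\ls\ell\la\eta\ra^2\,,\qquad\int_{|r|\le4\hbar\la\eta\ra}\frac{|W^\beta|^2}{\om_X}\dd r\ls\la\eta\ra^2\,.
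\ee
Bounding the two terms separately for all $r$, we also get
\be\lb{Int2}
\int\frac{|W^\beta|^2}\om\dd r\ls\frac1{\hbar^2}\int(\hbar+|z|)|V^\beta(z)|^2\dd z\ls\frac1{\hbar^2\lam^2}+\frac1{\hbar\lam}\ls N\tau^2\,.
\ee
By the Sobolev embedding, $\la\eta\ra^n\sup_x(|\vp|+|\grad_{x,\eta}\vp|)$ is bounded in $L^2(\dd\eta)$ for each $n$. The first estimate follows from \eqref{Int1}. So does the second one, since $\chi_{13}$ confines $x_1$ to a ball of radius $2d$ when $x_3$, $\eta_1$ and $\eta_3$ are fixed. For the third estimate, we integrate in $(x_2,\eta_2)$ first. By \eqref{Int1} and \eqref{Int2}, the resulting factor is
$$
\ls\min(\ell\la\eta_1\ra^2/N,\tau^2)\ls\tau^2\g(0,\eta_1)^2\,,
$$
and $\g(0,\eta_1)\le\g(\z_1)$.
\end{proof}

\subsection{The Morawetz estimate}

We use the standard calculus of the classes $S^m_{1,0}$ in the variable $\xi$: see \cite[Chapter VI]{Stein}. Since $\hbar\le d$, the operator $A^X$ has a symbol in a bounded subset of $S^{-1}_{1,0}$. Its kernel is therefore
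\be\lb{Kernel}
O(|\xi-\xi'|^{-2}\la\xi-\xi'\ra^{-n})\qquad\hbox{for every }n\,.
\ee
An operator of order $\le0$ is bounded on $L^2$, and its kernel decays rapidly off the diagonal. It is thus bounded on $L^2$ with any weight which changes at most by a factor $C\la\xi-\xi'\ra^C$ between $\xi$ and $\xi'$. This applies to all powers of $\om_X$, $\om$ and $w$, also when the operator acts on the pair $(1,3)$ or $(2,3)$. In particular
\be\lb{Temp}
\|w^{-1}A^X_{jl}\psi\|\ls\|w^{-1}\chi_{jl}\psi\|\,,\qquad1\le j<l\le3\,,
\ee
and similarly for $A^Y$.

\begin{Lem}\lb{L-Mor}
For a large enough constant $C_1$, the bounded quadratic form
$$
\fs(\psi):=\frac{C_1}d\|\psi\|^2-\la\psi,i[\cT_1+\cT_2,A]\psi\ra
$$
satisfies
\be\lb{Mor1}
\|w\psi\|^2+\hbar^2\|\om^{3/2}\psi\|^2\ls\ell^{6/5}\fs(\psi)\,,
\ee
and
\be\lb{Mor2}
|\la\psi,\Xi^>\ra|^2\ls\ell^{7/5}\fs(\psi)\,.
\ee
\end{Lem}

Lemma \ref{L-Short} and \eqref{Mor1} would give \eqref{Mor2} with $\ell^{11/5}$ instead of $\ell^{7/5}$. This would not be enough in Step 2 of section \ref{S-Proof}.

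\begin{proof}
\step1 Set $u:=\la p\ra^{-1}\chi\psi$, so that $\|u\|+\|pu\|\ls\|\psi\|$. The operator $[p^2,\chi]$ has order one and coefficients $O(\hbar/d)$. Hence
$$
-\la\psi,i[\cT_1+\cT_2,A^X]\psi\ra=\frac1\hbar\la u,i[p^2,Z\cdot p+p\cdot Z]u\ra+O(\|\psi\|^2/d)\,.
$$
One has $i[p^2,Z\cdot p+p\cdot Z]=4p\cdot(\grad Z)p-\Delta\operatorname{div}Z$. The field $Z$ is a positive combination of gradients of the functions $a_R:=(R^2+|\xi|^2)^{1/2}$ with $R=2^j$. These satisfy
$$
\grad^2a_R=a_R^{-1}(I-a_R^{-2}\xi\otimes\xi)\ge0\,,\qquad-\Delta^2a_R=15R^4a_R^{-7}\,.
$$
Let $\grad_\perp$ be the component of $\grad_\xi$ orthogonal to $\xi$, and $b(\xi):=(\log(2+|\xi|))^{-6/5}$. Keeping the terms with $R=1$ and $R\approx\la\xi\ra$, we find that
$$
\la u,i[p^2,Z\cdot p+p\cdot Z]u\ra\gtrsim\int I(u)\,,
$$
where the outer integral is over $X_1+X_2$, $Y_1$ and $Y_2$, and
$$
I(u):=\int\left(|\grad_\perp u|^2+b|\grad u|^2+b\frac{|u|^2}{\la\xi\ra^2}\right)\frac{\dd\xi}{\la\xi\ra}\,.
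$$
The same computation applies to $A^Y$. For $C_1$ large, $\fs(\psi)$ thus dominates both $\|\psi\|^2/d$ and $\hbar^{-1}\int I(u)$. Now $\om_X=(\hbar\la\xi\ra)^{-1}$. Moreover $b\gtrsim\ell^{-6/5}$ for $|\xi|\ls1/\hbar$, and $\om_X\ls1$ elsewhere. Therefore
\be\lb{Mor3}
\|\om_X^{1/2}pu\|^2+\hbar^2\|\om_X^{3/2}u\|^2\ls\ell^{6/5}\fs(\psi)\,.
\ee

\step2 We claim that, for each unit ball $\mathsf B$ centered at $\xi_0$,
\be\lb{Ball}
\int_{\mathsf B}|u|^2\dd\xi\ls b^{-1/3}R\,I(u)\,,\qquad\hbox{where }R:=\la\xi_0\ra\hbox{ and }b:=b(\xi_0)\,.
\ee
On the region $\Sigma$ where $\la\xi\ra\approx R$, the Sobolev inequality gives $\|u\|^2_{L^6(\Sigma)}\ls b^{-1}R\,I(u)$. This proves \eqref{Ball} when $R$ is bounded.

For large $R$, let $\mathsf Q\supset\mathsf B$ be a box centered at $\xi_0$, with side $Rb$ in the direction of $\xi_0$ and sides $Rb^{1/2}$ in the two orthogonal directions. On $\mathsf Q$, the derivatives in these two directions are bounded by $|\grad_\perp u|+Cb^{1/2}|\grad u|$. Dilating the short side by $b^{-1/2}$ turns $\mathsf Q$ into a cube. The Poincar\'e--Sobolev inequality on this cube gives
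$$
\|u-u_{\mathsf Q}\|^2_{L^6(\mathsf Q)}\ls b^{-1/3}\int_{\mathsf Q}(|\grad_\perp u|^2+b|\grad u|^2)\dd\xi\ls b^{-1/3}R\,I(u)\,,
$$
where $u_{\mathsf Q}$ is the mean of $u$ on $\mathsf Q$. Finally
$$
|u_{\mathsf Q}|^2\le|\mathsf Q|^{-1/3}\|u\|^2_{L^6(\Sigma)}\ls b^{-5/3}I(u)\ls R\,I(u)\,,
$$
and \eqref{Ball} follows.

\step3 When the other variables are fixed, $\eta_2+\xi/2$ is constant. We sum \eqref{Ball}, with the summable weight $\la\eta_2\ra^{-4}$, over a covering of $\{|\xi|\le1/\hbar\}$ by unit balls. With $w_X:=\om_X^{1/2}\la\eta_2\ra^{-2}$, this gives
\be\lb{Mor4}
\|w_Xu\|^2\ls\ell^{2/5}\fs(\psi)\,.
\ee
Now
\be\lb{pdec}
\la p\ra=\la p\ra^{-1}+(p\la p\ra^{-1})\cdot p\,,
\ee
where the operators $\la p\ra^{-1}$ and $p\la p\ra^{-1}$ have order $\le0$. Since $\chi\psi=\la p\ra u$, the bounds \eqref{Mor3} and \eqref{Mor4} imply the $X$ part of \eqref{Mor1} for $\chi\psi$. On the support of $1-\chi$, one has $\hbar^2\om_X^3\le\om_X\le1/d$. The $Y$ part is identical, and \eqref{Mor1} is proved.

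\step4 With $r$ and $\eta$ as in \eqref{Int1}, split $\Xi^>=\Xi'+\Xi''$, where $\Xi':=\sigma(|r|/2\hbar\la\eta\ra)\Xi^>$. By \eqref{Int1}, $\|w^{-1}\Xi''\|\ls1$, so that \eqref{Mor1} gives $|\la\psi,\Xi''\ra|^2\ls\ell^{6/5}\fs(\psi)$.

On the support of $\Xi'$, one has
$$
|pW^>|=|\grad V^>(X_1-X_2)|\ls|r|^{-2}\la\lam r\ra^{-4}\,.
$$
Since $\hbar\grad_X=\frac12\hbar\grad_x+\grad_\eta$, the action of $p$ on the cutoff and on $\vp\otimes\vp$ is harmless. Arguing as for \eqref{Int1} and using \eqref{pdec}, we get
$$
\|w_X^{-1}\Xi'\|+\|w_X^{-1}\la p\ra\Xi'\|\ls\ell^{1/2}\,.
$$
Finally $\la\psi,\Xi'\ra=\la u,\la p\ra\Xi'\ra+\la(1-\chi)\psi,\Xi'\ra$, and \eqref{Mor2} follows from \eqref{Mor4}.
\end{proof}

\begin{Lem}\lb{L-ComA}
For $j=2,3$,
$$
|\la\psi',[A_{1j},W_{12}]\psi\ra|\ls\|\om\psi'\|\,\|\om\psi\|\,.
$$
Moreover $\|[A^X,\Phi(X_1)]\|\ls\hbar\|\grad\Phi\|_{L^\infty}$ for each Lipschitz function $\Phi$, and similarly for $A^Y$.
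\end{Lem}

\begin{proof}
The second statement follows from \eqref{Kernel} and Schur's test. For the first one, observe that $A^X_{1j}$ commutes with $V(Y_1-Y_2)$. In the variable $\xi$ of the pair $(1,j)$, translated by a constant, $V(X_1-X_2)/\hbar$ is a bounded multiple of $\hbar^{-2}|\xi|^{-1}$, and $\hbar\om_X\approx\la\xi\ra^{-1}$. By \eqref{Kernel}, it suffices to show that the kernel
$$
\left(1+\frac1{|\xi|}\right)\frac{\la\xi-\xi'\ra^{-n}}{|\xi-\xi'|}\left(1+\frac1{|\xi'|}\right)
$$
is bounded on $L^2$. The middle factor is dominated by the kernel of $(1-\Delta)^{-1}$ plus a bounded, rapidly decaying function. The first part is handled by Hardy's inequality. The second part maps $L^1+L^2$ to $L^2\cap L^\infty$, which suffices since $|\xi|^{-1}\in L^2+L^\infty$.
\end{proof}

\subsection{Estimates in Fourier variables}

We abbreviate $\g_j=\g(\z_j)$ and $\g_j'=\g(\z_j')$, and we set
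$$
m:=\g^2(\vartheta+\one_{|\z|\le5L})\,,\qquad\fw(\z_1,\z_2):=\int|\hat W|\,|\hat\vp(\z_1')|\,|\hat\vp(\z_2')|\dd q\,.
$$
For $b=b(q,\z_1,\z_2)\ge0$, let $\sV[b]$ be the operator defined by
$$
\widehat{\sV[b]\psi}(\z_1,\z_2):=N^{-1/2}\int b\,|\hat W|\,\hat\psi(\z_1')\,|\hat\vp(\z_2')|\dd q\,.
$$

\begin{Lem}\lb{L-Fourier}
(a) The kernel $\fw$ is bounded on $L^2$, one has $\g_1\approx\g_2$ on its support, and $\|m_1D_1^{-1/2}\fw\|_{L^2}\ls1$.

(b) One has $\Pi_1\Xi=\Pi_2\Xi^{\sigma(4\cdot)}+\varrho$ and $\Pi_1\Pi_2\Xi=\Xi^{\sigma^2}+\varrho'$, where $\|\g_2^{-1}\varrho\|+\|\varrho'\|\ls\tau$.

(c) $\|\sV[m_2D_2^{-1/2}]\|\ls\tau$.

(d) $\|\sV[e/(\g_1\g_1'\g_2)]\|\ls\tau$, where $e:=\g(q)\max(\g_1,\g_1')\one_{|\z_1|\le16\lam}$.

(e) Each of the operators
$$
(1-\Pi_1)\sV^\sigma\,,\quad(1-\Pi_1)\sV^>\,,\quad\Pi_1\sV^<-\sV^<\Pi_1\,,\quad\Pi_2\sV-\sV^\sigma
$$
is of the form $\g_1\g_2O(\tau)\g_1$, and $A_{13}\sV^<-\sV^<A_{13}$ is of the form $\g_2O(\tau)$. Here $O(\tau)$ stands for an operator of norm $\ls\tau$.
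\end{Lem}

\begin{proof}
For each $n$ and all functions $f_1,f_2\ge0$ of $(q,\z_1')$, one has
\be\lb{Basic}
\left\|\int(f_1+f_2)|\hat\psi(\z_1')|\la\eta_2\ra^n|\hat\vp(\z_2')|\dd q\right\|\ls\Big(\sup_{\z_1'}\|f_1\|_{L^2_q}+\big\|\sup_{\z_1'}f_2\big\|_{L^1_q}\Big)\|\psi\|\,.
\ee
For $f_1$, this follows from the Cauchy--Schwarz inequality in $q$ with the weight $\la k_2+q\ra^{-2}$. For $f_2$, it follows from Minkowski's inequality.

When $|\z_2'|\le L$, one has $\g_2\approx\g(q)$. Moreover $m_2^2/D_2\ls\la\eta_2\ra^3f_0(q)$, where
$$
f_0(q):=\frac{L^2}{\lam^2}\one_{|q|\le7L}+\frac{|q|}{\lam^2}\one_{7L\le|q|\le9\lam}\,.
$$
We also use repeatedly that $|\hat W|\ls\la\eta_1\ra\la\eta_2\ra/|q|$ and that $\max(\g_j,\g_j')\gtrsim\g(q)$.

(a) The function $\vp_*(k):=\|\la\eta\ra\hat\vp(k,\cdot)\|_{L^2}$ is bounded in $L^1\cap L^2$. Convolution with $\vp_*$ therefore maps $L^2$ to $L^2\cap L^\infty$. Since $|q|^{-1}\in L^1+L^\infty$, the kernel $\fw$ is bounded. On its support, $\g_1\approx\g(q)\approx\g_2$. The last bound follows from \eqref{Basic}, because $\int f_0|q|^{-2}\dd q\ls L^3/\lam^2+1\ls1$.

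(b) The remainders are obtained by inserting in $\Xi$ a factor $O(L/\lam)$ supported in $\{\lam/2\le|q|\le3\lam\}$. By \eqref{Basic}, their norms are $O(L/\sqrt\lam)$.

(c) Use $|\hat W|\le\hbar^{-1}|q|^{-2}$, and apply \eqref{Basic} with $f_2$ on $\{|q|\le1\}$ and $f_1$ elsewhere. The squared norm is $\ls(L^2+\log N)/(N\hbar^2\lam^2)\ls\tau^2$.

(d) One has $e/(\g_1\g_1'\g_2)\ls\lam\la\eta_1\ra^{-1}\one_{|\z_1|\le16\lam}$. For fixed $\z_1'$, the variable $q$ stays in a ball of radius $16\lam$, on which the integral of $|q|^{-2}$ is $O(\lam)$. By \eqref{Basic}, the squared norm is $\ls\lam^3/N$.

(e) The first three operators are obtained by inserting in $\sV$ a factor $O(e)$; for the third one, this follows from \eqref{Adm} with $|q|\le6\lam$. Thus (d) applies.

The fourth operator is obtained by inserting a factor $O(L/\lam)$ supported in $\{|q|\approx\lam\}$. There $\g_2\approx1$ and $\g_1\g_1'\gtrsim\g(0,\eta_1)$, so that $|\hat W|/(\g_1\g_1')\ls\la\eta_2\ra+\hbar^{-1}\lam^{-2}$. By \eqref{Basic}, the squared norm of $\g_1^{-1}\g_2^{-1}(\Pi_2\sV-\sV^\sigma)\g_1^{-1}$ is $\ls L^2\lam N^{-1}(1+\hbar^{-2}\lam^{-4})\ls\tau^2$.

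Finally, expand the potential in $\sV^<$ as a Fourier integral. By Lemma \ref{L-ComA}, $[A^X_{13},e^{iq\cdot X_1}]$ and $[A^Y_{13},e^{iq\cdot Y_1}]$ have norms $O(\hbar|q|)$. The proof of \eqref{Basic} applies to these operator-valued integrands, with $f_1=|q|^{-1}\g(q)^{-1}\one_{|q|\le6\lam}$. It gives the bound $\lam/\sqrt N\ls\tau$.
\end{proof}

\begin{Lem}\lb{L-Quartic}
For $u=g$ or $u=\Pi$, the operator on $\fK^{\otimes2}$ obtained by replacing $\hat W$ in \eqref{WFourier} with
$$
\frac{|\hat W|\,|u(\z_1)-u(\z_1')|}{N\g_1\g_1'\g_2\g_2'}
$$
has norm $\ls\tau$.
\end{Lem}

\begin{proof}
An upper index $-$ denotes the minimum of the values at $\z_j$ and at $\z_j'$. By \eqref{Adm}, the kernel is $\ls N^{-1}|\hat W|\one_{|\z_1|^-\le8\lam}/(\g_1^-\g_2^-)$. Fix $\eta_1$, $\eta_2$ and $k_1+k_2$.

Where $|\z_2|^-\ge\lam$, the kernel is $\ls\lam(N\hbar)^{-1}|q|^{-2}/\la k_1\ra^-$. Convolution with $|q|^{-2}$ is multiplication by $C/|x|$, so that Hardy's inequality gives the bound $\lam/(N\hbar)$.

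Where $|\z_2|^-\le\lam$, one has $1/(\g_1^-\g_2^-)\ls\lam^2/(\la\z_1\ra^-\la\z_2\ra^-)$. By \eqref{What}, the kernel is
$$
\ls\frac{\lam^2}N\min\left(\frac1{|q|},\frac1{\hbar|q|^2}\right)\sum_{j=1,2}\frac{\one_{|k_j|^-\le8\lam}}{\la k_j\ra^-}\,.
$$
Its Hilbert--Schmidt norm is $\ls\lam^{5/2}/(N\sqrt\hbar)$. We conclude with \eqref{Small}.
\end{proof}

\section{Proof of Lemma \ref{L-Key}}\lb{S-Key}

Fix $t$ and a symmetric vector in $H^2(\bR^{6N})$, with excitation vector $\Om$. We write $\la\mathcal O\ra:=\la\Om,\mathcal O\Om\ra$, and we abbreviate $\Theta(\cG)$ and $\Theta'(\cG)$ by $\Theta$ and $\Theta'$ inside such brackets. Set
$$
\Om^\sharp:=\Pi_1\Pi_2\Om^{(2)}\,,\qquad\cS:=\fs(\Om^\sharp)\,,\qquad\cD:=\la\Theta'\dG(D)\ra\,.
$$

The letter $y$ denotes the operator $\cG$ acting on the spectators. It commutes with all operators acting on the labelled particles, and it differs from the full $\cG$ by $O(1)$. Consequently, if $\theta(y)$ is a product of powers of $y$ and $\Theta'(y)$, then
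\be\lb{Rule1}
\|\theta(y)\g_1\cdots\g_j\Om^{(j)}\|^2\ls\la\theta(\cG)^2\cG^j\ra\,,\qquad j\le3\,.
\ee
Similarly, using \eqref{Mor1} for the second inequality,
\be\lb{Rule2}
\|y^{-1/2}\Theta'(y)^{1/2}\g_1D_2^{1/2}\Om^{(2)}\|^2\ls\cD\,,\qquad\|y^{-1/2}w\Pi_1\Pi_2\Pi_3\Om^{(3)}\|^2\ls\ell^{6/5}\cS\,.
\ee

\subsection{The generator in Fock space}

Write
$$
\bH=\sum_j(\cT+(1-\tfrac1N)U)_j+\frac1N\sum_{j<l}\tilde W_{jl}\,,\qquad\tilde W:=W-U_1-U_2\,.
$$
Since $U$ is odd and $|\vp|^2$ is even in $\eta$, one has $\la\vp,U\vp\ra=0$, and hence $P_2\tilde WP_2=0$. Expanding $\tilde W$ with respect to $P$ and $Q$, we see that the second sum acts on excitation vectors as the quadratic form
$$
c\,\dG(E)-\tfrac{\cN-1}N\dG(U)+\cH_4+(\cH_2+\cH_3+\cH_3'+\hbox{adjoint})\,.
$$
Here $(E\psi)(1):=\vp(1)\int W\,\overline{\vp(2)}\psi(2)$, and
$$
\ba
\la\Om',\cH_2\Om\ra&:=\tfrac12\la\Om'^{(2)},\Xi\otimes c\,\Om\ra\,,&\la\Om',\cH_3\Om\ra&:=\la\Om'^{(2)},\sV c\,\Om^{(1)}\ra\,,\\
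\la\Om',\cH_4\Om\ra&:=\tfrac1{2N}\la\Om'^{(2)},W\Om^{(2)}\ra\,,&\quad\la\Om',\cH_3'\Om\ra&:=-\tfrac1{\sqrt N}\la\Om'^{(2)},c\,\Om^{(1)}\otimes U\vp\ra\,.
\ea
$$
The projections $Q$ are not needed, since $\Om$ and $\Om'$ lie in the Fock space over $Q\fK$, which is invariant under $\cL$. The letter $c$ stands for various functions of $\cN$ bounded by $1$. They commute with $\cL$ and play no role in the estimates, so we omit them.

Next consider the first sum in $\bH$, together with $\d_t\cL$. The commutators of $\cT$ and $U$ with $g$ and with $B$ vanish on $\vp$, because $g$ and $\Pi$ are constant on $\{|\z|\le4L\}$. They are therefore represented in Fock space by commutators with $\dG(\cT)$ and $\dG(U)$. The remaining part of the derivative of $\cG$ is
$$
-g_*\sum_j\big(\d_tP+i[\cT+(1-\tfrac1N)U,P]\big)_j\,.
$$
This operator has norm $O(1)$ by \eqref{Resid}, and it changes $\cG$ by $O(1)$. Its contribution to $\la\dot\cL\ra$ is thus $O(\la\Theta'\ra)$.

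It remains to estimate the commutators of $\Theta(\cG)$ and $\cB$ with $\dG(\cT)$, $\dG(U)$, $\dG(E)$, $\cH_3'$, $\cH_2$, $\cH_3$ and $\cH_4$. All the bounds below involve bounded forms, which will also prove that $\dot\cL$ is bounded.

\subsection{The mean-field terms}

By Lemma \ref{L-Weight} and the definition of $\fs$,
\be\lb{Kin}
\la i[\dG(\cT),\Theta(\cG)]\ra\le C\la\Theta\ra-c_0\cD\,,\qquad\la i[\dG(\cT),\cB]\ra\le\frac Cd\la\cG^2\ra-\cS\,.
\ee
For the second inequality, we have also used that $i[\cT,\Pi]=k\cdot\grad_\eta\Pi$ is bounded and supported where $\g=1$.

By \eqref{Uform} and \eqref{Adm}, for $u=g$ or $u=\Pi$,
$$
|\hat W(q,\eta)\hat\rho(q)|\,|u(\z)-u(\z')|\ls\la q\ra^{-4}\g(\z)\g(\z')\,.
$$
Moreover $\|[U_1,A]\|\ls1$ by Lemma \ref{L-ComA}. The kernel of $E$ is bounded in modulus by $\fw(\z,(-k',\eta'))$, up to a reflection of $\hat\vp$ in the second factor. As in Lemma \ref{L-Fourier} (a), this majorant is bounded on $L^2$, and $\g(\z)\approx\g(\z')$ on its support. With \eqref{Rule1}, it follows that the commutators of $\dG(U)$ and $\dG(E)$ with $\Theta(\cG)$ are $O(\la\Theta\ra)$, and that their commutators with $\cB$ are $O(\la\cG^2\ra)$.

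Finally, $\cH_3'$ creates an excitation on which $g=g_*$ and $\Pi=0$. It commutes with $\cB$, and
$$
|\la[\Theta(\cG),\cH_3']\ra|\ls g_*N^{-1/2}\la\Theta'\cN^2\ra^{1/2}\la\Theta'\cN\ra^{1/2}\le g_*\la\Theta'\cN\ra\ls\la\Theta\ra\,.
$$

\subsection{Estimating the commutators with $\Theta(\cG)$}

\step1 The commutator $[\Theta(\cG),\cH_2]$ is obtained by inserting the factor
$$
\delta:=\Theta(y+g_1+g_2)-\Theta(y)
$$
in the Fourier integral for $\Xi$. Set $\delta^>:=\sigma(|q|/3\lam)(\Theta(y+2)-\Theta(y))$. By \eqref{Supp} and \eqref{Mor2}, the contribution of $\delta^>$ is $\ls\ell^{7/10}\cS^{1/2}\la\Theta'^2\ra^{1/2}$.

On the support of the integrand, $|\delta-\delta^>|\ls\Theta'(y)(m_1+m_2)$. Indeed, if $|q|\le6\lam$, then $m_j\ge\g_j^2$, and both $\delta$ and $\delta^>$ are $O(\Theta'(y)(\g_1^2+\g_2^2))$. If $|q|\ge6\lam$, then $|g_j-1|\le m_j$.

Let $\tilde\Om$ be the Fock vector whose Fourier kernels are the moduli of those of $\Theta'(\cG)^{1/2}\Om$, and let $b:=m_1D_1^{-1/2}\fw$. By symmetry, the contribution of $\delta-\delta^>$ is
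$$
\ls\int D(\z)^{1/2}\|a(\z)\tilde\Om\|\,\|a^*(b(\z,\cdot))\tilde\Om\|\dd\z\,.
$$
Since $b\ls\g_2\fw$, the canonical commutation relations and Lemma \ref{L-Fourier} (a) give
$$
\int\|a^*(b(\z,\cdot))\tilde\Om\|^2\dd\z=\|b\|_{L^2}^2\|\tilde\Om\|^2+\int\|a(b(\z,\cdot))\tilde\Om\|^2\dd\z\ls\la\Theta'\cG\ra\,.
$$
Therefore
\be\lb{T2}
|\la[\Theta(\cG),\cH_2]\ra|\ls\ell^{7/10}\cS^{1/2}\la\Theta'^2\ra^{1/2}+\cD^{1/2}\la\Theta\ra^{1/2}\,.
\ee

\step2 For $\cH_3$, with $g_1':=g(\z_1')$, the corresponding factors are
$$
\delta:=\Theta(y+g_1+g_2)-\Theta(y+g_1')\,,\qquad\delta^>:=\sigma(|q|/3\lam)(\Theta(y+2)-\Theta(y+g_1'))\,.
$$
The contribution of $\delta^>$ is $\la\Om^{(2)},\sV^>\psi\ra$, where $\psi:=(\Theta(y+2)-\Theta(y+g_1))\Om^{(1)}$. Split
$$
\sV^>=\Pi_1\Pi_2\sV^>+(1-\Pi_1)\sV^>\,.
$$
By Lemma \ref{L-Short} and \eqref{Mor1}, the first part contributes $O(\tau\ell^{3/5}\cS^{1/2}\la\Theta'^2\cG\ra^{1/2})$. By Lemma \ref{L-Fourier} (e) and \eqref{Rule1}, the second part contributes $O(\tau\la\Theta'\cG^2\ra)$.

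Next we claim that
$$
|\delta-\delta^>|\ls\Theta'(y)(\g_1\g_1'm_2+e)\,,
$$
with $e$ as in Lemma \ref{L-Fourier} (d). If $|\z_1|\le16\lam$, both $\delta$ and $\delta^>$ are $O(\Theta'(y)e)$, by \eqref{Adm}. Suppose that $|\z_1|>16\lam$, so that $g_1=1$. If $|q|\le6\lam$, then $g_1'=1$, and both terms are $O(\Theta'(y)m_2)$. If $|q|\ge6\lam$, then $\delta-\delta^>=\Theta(y+1+g_2)-\Theta(y+2)$, which obeys the same bound. In both cases, $m_2\ne0$ forces $|q|\le9\lam$, and hence $\g_1=\g_1'=1$. This proves the claim.

For the term with $m_2$, we use Lemma \ref{L-Fourier} (c) and \eqref{Rule2}, placing $y^{-1/2}$ on $\Om^{(2)}$ and $y^{1/2}$ on $\Om^{(1)}$. For the term with $e$, we use Lemma \ref{L-Fourier} (d) and \eqref{Rule1}. Altogether
\be\lb{T3}
|\la[\Theta(\cG),\cH_3]\ra|\ls\tau\ell^{3/5}\cS^{1/2}\la\Theta'^2\cG\ra^{1/2}+\tau\cD^{1/2}\la\Theta'\cG^2\ra^{1/2}+\tau\la\Theta'\cG^2\ra\,.
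\ee

\step3 For $\cH_4$, the factor is $O(\Theta'(y)(|g_1-g_1'|+|g_2-g_2'|))$. Lemma \ref{L-Quartic} and \eqref{Rule1} give
\be\lb{T4}
|\la[\Theta(\cG),\cH_4]\ra|\ls\tau\la\Theta'\cG^2\ra\,.
\ee

\subsection{Estimating the commutators with $\cB$}

\step1 In $[\cB,\cH_2]$, only the terms in which $B$ acts on a newly created particle remain. Up to numerical factors, they are
$$
I_1:=\la\Om^{(2)},B_{12}\Xi\otimes\Om\ra\,,\qquad I_2:=\la\Om^{(3)},B_{13}(\Xi\otimes\Om^{(1)})\ra\,.
$$
By Lemma \ref{L-Fourier} (b), $I_1=\la\Om^\sharp,A(\Xi^{\sigma^2}+\varrho')\otimes\Om\ra$. Then \eqref{Temp}, Lemma \ref{L-Short} and \eqref{Mor1} give
$$
|I_1|\ls\ell^{11/10}\cS^{1/2}\|\Om\|+\tau\la\cG^2\ra\,.
$$
Since $\Pi_2$ and $\g_2$ commute with $A_{13}$, Lemma \ref{L-Fourier} (b) also gives
$$
I_2=\la\Pi_1\Pi_2\Pi_3\Om^{(3)},A_{13}(\Xi^{\sigma(4\cdot)}\otimes\Pi\Om^{(1)})\ra+O(\tau\la\cG^3\ra)\,.
$$
We place $y^{-1/2}w$ on the left and its inverse on the right, and we use \eqref{Rule2}, \eqref{Temp} and the second bound in Lemma \ref{L-Short}. This yields
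\be\lb{B2}
|\la[\cB,\cH_2]\ra|\ls\ell^{11/10}\cS^{1/2}\big(\|\Om\|+d^{3/2}\la\cG^2\ra^{1/2}\big)+\tau\la\cG^3\ra\,.
\ee
The factor $d^{3/2}$ is the reason for the cutoff $\chi$.

\step2 Up to numerical factors, $\la[\cB,\cH_3]\ra$ is the sum of
$$
\la\Om^{(2)},B_{12}\sV\Om^{(1)}\ra\,,\quad\la\Om^{(3)},B_{23}\sV\Om^{(2)}\ra\,,\quad\la\Om^{(3)},(B_{13}\sV-\sV B_{13})\Om^{(2)}\ra\,,
$$
where $\sV$ acts on particle $1$ and creates particle $2$. Call \emph{negligible} an operator of the form $\g_1\g_2\g_3O(\tau)\g_1\g_3$, with $\g_3$ omitted in the two-body case. By \eqref{Rule1}, such an operator contributes $O(\tau\la\cG^3\ra)$. By Lemma \ref{L-Fourier} (e), \eqref{Supp} and the bound $\Pi\le\g\le1$, the following identities hold up to negligible operators:
$$
\ba
B_{12}\sV&\simeq\Pi_1\Pi_2A_{12}\sV^\sigma\,,&B_{23}\sV&\simeq\Pi_1\Pi_2\Pi_3A_{23}\sV^\sigma\Pi_3\,,\\
B_{13}\sV^>&\simeq\Pi_1\Pi_2\Pi_3A_{13}\sV^>\Pi_3\,,&\quad\sV^>B_{13}&\simeq\Pi_1\Pi_2\Pi_3\sV^>\Pi_1A_{13}\Pi_1\Pi_3\,.
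\ea
$$
For instance, the second identity follows from
$$
\Pi_2\sV=\Pi_1\sV^\sigma+(1-\Pi_1)\sV^\sigma+(\Pi_2\sV-\sV^\sigma)\,,
$$
since $\Pi_1$ and $\g_1$ commute with $A_{23}$. Moreover $B_{13}\sV^<-\sV^<B_{13}$ is negligible, by Leibniz's rule and Lemma \ref{L-Fourier} (e).

The four remaining terms are estimated by \eqref{Temp}, the third bound in Lemma \ref{L-Short}, and \eqref{Mor1} or \eqref{Rule2}. We obtain
\be\lb{B3}
|\la[\cB,\cH_3]\ra|\ls\tau\ell^{3/5}\cS^{1/2}\la\cG^3\ra^{1/2}+\tau\la\cG^3\ra\,.
\ee

\step3 Up to numerical factors, $\la[\cB,\cH_4]\ra$ is the sum of
$$
\frac1N\la\Om^{(2)},[B_{12},W_{12}]\Om^{(2)}\ra\qquad\hbox{and}\qquad\frac1N\la\Om^{(3)},[B_{13},W_{12}]\Om^{(3)}\ra\,.
$$
Apply Leibniz's rule. By Lemma \ref{L-Quartic}, the commutators of $W_{12}$ with the factors $\Pi$ contribute $O(\tau\la\cG^3\ra)$. By Lemma \ref{L-ComA}, the commutators with $A$ contribute
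$$
\ls\frac1N\|y^{1/2}\om\,\Pi_1(1-\Pi_2)\Om^{(2)}\|^2+\frac1N\|y^{1/2}\om\,\Om^\sharp\|^2\,.
$$
Hardy's inequality in $x_2$, together with $|k_2|(1-\Pi_2)\ls\lam\g_2$, bounds the first term by $C\lam^2N^{-1}\la\cG^3\ra$. For the second term, \eqref{Small} and Young's inequality give, for each $\nu>0$,
$$
\frac{y\om^2}N=\frac y{N\hbar^{4/3}}(\hbar^2\om^3)^{2/3}\le\nu\hbar^2\om^3+C\nu^{-2}\tau^3y^3\,.
$$
Choosing for $\nu$ a small multiple of $\ell^{-6/5}$ and using \eqref{Mor1}, we get
\be\lb{B4}
|\la[\cB,\cH_4]\ra|\le\tfrac12\cS+C\tau\la\cG^3\ra+C\ell^{12/5}\tau^3\la\cG^5\ra\,.
\ee

\subsection{Conclusion}

We add the estimates \eqref{Kin}--\eqref{B4} and those for the mean-field terms, multiplying the ones for $\cB$ by $\mu$. By Young's inequality, the factors $\cD^{1/2}$ and $\cS^{1/2}$ are absorbed by the negative terms $-c_0\cD$ and $-\frac12\mu\cS$. Since $\Theta'(y)\approx y+y^2/M$, $\tau\ell^3\ls1/M$ and $\Theta(y)^2\ge y^4+y^5/M$, we arrive at
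$$
\la\dot\cL\ra\ls\left(\frac\mu d+\frac{\ell^{7/5}}\mu+\mu d^3\ell^{11/5}\right)\la\Theta\ra+\mu\ell^{11/5}\|\Om\|^2+\frac{\la\Theta^2\ra}M\,.
$$
By our choice of $d$ and $\mu$, each of the three terms in parentheses equals $\ell^{39/40}$. Besides, $\mu\ell^{11/5}\le\ell^3$ and $\la\Theta\ra\le\la\cL\ra$.

It remains to compare $\la\Theta^2\ra$ with $\la\cL^2\ra$. Since $\Theta(y+g_1+g_2)=\Theta(y)+O(\Theta'(y))$, and since $\Theta(y)$ commutes with $B\ge0$,
$$
\operatorname{Re}\la\Theta(\cG)\Om,\cB\Om\ra\ge-C\|\Theta'(y)^{1/2}\Om^\sharp\|^2\ge-C\la\Theta\cG\ra\,.
$$
Hence
$$
\la\cL^2\ra\ge\la\Theta^2\ra-C\mu\la\Theta\cG\ra\ge\tfrac12\la\Theta^2\ra-C\mu^2\la\cG^2\ra\,.
$$
As $\mu^2\ls M$, this gives $\la\Theta^2\ra/M\ls\la\cL^2\ra/M+\la\cL\ra$, and Lemma \ref{L-Key} is proved. \qed

\appendix

\section{The Hartree Equation and its Classical Limit}\lb{A-Hartree}

We prove Proposition \ref{P-Reg}, and we may assume that $s\ge4$. Write $U_\hbar[\phi]$ for the last expression in \eqref{Uform}, with
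$$
\hat\rho(q)=\int e^{-iq\cdot x}\cos(\hbar q\cdot\eta/2)|\phi|^2\dd x\dd\eta\,.
$$
This makes sense for $\hbar=0$. In that case, \eqref{Hphi} is the equation satisfied by
$$
\phi_0:=(2\pi)^{-3/2}\int h(t,x,v)e^{iv\cdot\eta}\dd v\,,
$$
which is bounded in the Schwartz class on $[0,T]$. With $\phi_*(k):=\|\hat\phi(k,\cdot)\|_{L^2}$, one has $|\hat\rho(q)|\le\int\phi_*(k+q)\phi_*(k)\dd k$. In particular $\|\la q\ra^s\hat\rho\|_{L^2\cap L^\infty}\ls\|\phi\|_s^2$.

\smallskip
First let $\hbar>0$ be fixed. The bound $|\hat W|\le\hbar^{-1}|q|^{-2}$ and Hardy's inequality give
$$
\|U_\hbar[\phi]\phi\|_s\ls\hbar^{-1}\|\phi\|_0\,\|k\hat\phi\|_{L^2}\,\|\phi\|_s\,,
$$
and the nonlinearity is locally Lipschitz for $\|\cdot\|_s$. The free flow changes $\|\cdot\|_s$ by at most $e^{Ct}$. Moreover $\|k\hat\phi\|_{L^2}\le2\|\grad K\|_{\mathrm{HS}}$. The latter norm is controlled by conservation of the Hartree energy, since $\|V\star\rho\|_{L^\infty}\le2\|\grad K\|_{\mathrm{HS}}$ by Hardy's inequality. Thus the solution is global. For each $\hbar_0>0$, the norm $\|\phi(t)\|_s$ is bounded on $[0,T]$ uniformly in $\hbar\in[\hbar_0,1]$.

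\smallskip
Next we use the bound $|\hat W|\le|\eta|/|q|$. For $\z'=(k-q,\eta)$, one has
$$
|\la\z\ra^s-\la\z'\ra^s|\ls|q|(\la\z'\ra^{s-1}+\la q\ra^{s-1})\,.
$$
Young's inequality for convolutions then gives, uniformly in $\hbar\in[0,1]$,
\be\lb{A1}
\|[\la\z\ra^s,U_\hbar[\phi]]\psi\|\ls\|\phi\|_s^2\|\psi\|_s\,,
\ee
and
\be\lb{A2}
\|(U_\hbar[\phi]-U_\hbar[\phi'])\psi\|_s\ls(\|\phi\|_s+\|\phi'\|_s)\|\phi-\phi'\|_s\|\psi\|_{s+1}\,.
\ee
Taylor expansion of the sine and the cosine shows that $\|(U_\hbar[\phi_0]-U_0[\phi_0])\phi_0\|_s\ls\hbar^2$. Since $U_\hbar[\phi]$ is real-valued, the energy estimate for $\psi:=\phi-\phi_0$ reads
$$
\frac{\mathrm d}{\mathrm dt}\|\psi\|_s\ls(1+\|\psi\|_s)^2\|\psi\|_s+\hbar^2\,,\qquad\psi(0)=0\,.
$$
Hence $\|\psi(t)\|_s\ls\hbar^2$ on $[0,T]$ for $\hbar\le\hbar_0(s,T)$. For $\hbar\ge\hbar_0$, the same bound follows from the preceding paragraph.

Finally, $\grad_\eta\phi$ solves
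$$
(i\d_t-\cT-U_\hbar[\phi])\grad_\eta\phi=(\grad_\eta U_\hbar[\phi])\phi\,.
$$
Since $|\grad_\eta\hat W|\le1/|q|$, the right-hand side is bounded for $\|\cdot\|_s$. The bound on $\|\grad_\eta\phi\|_s$ follows from \eqref{A1} and Gronwall's lemma. \qed

\end{document}
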